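# Connective $K$-motives and Koszul duality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a *filtered* Koszul duality for Langlands dual Kac–Moody flag varieties over the integers. It identifies a category of motivic sheaves with a category of connective $K$-motives and exchanges their Bott elements. Graded and ungraded Koszul duality are its two fibres.

In finite and affine type, we show that these fibres are related by functors forgetting the grading if and only if the bad primes are invertible. This confirms an expectation of Riche and refutes one of Achar–Riche. We also show that the characters of tilting perverse sheaves are not always given by $p$-Kazhdan–Lusztig polynomials.

## 1. Introduction

Let $G\supset B$ be a complex Kac–Moody group with a Borel subgroup. Write $X=G/B$ for its flag variety and $X^\vee=G^\vee/B^\vee$ for that of the Langlands dual group. Coefficients lie in a principal ideal domain $\Lambda$, possibly a field. All sheaves on flag varieties are constructible along Bruhat cells.

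For reductive $G$ and $\Lambda=\mathbb Q$, Eberhardt [Eb] constructs a commutative square

$$\begin{array}{ccc}
D^{\rm mix}(X)&\xrightarrow{\ \widehat{\rm Kos}\ }&D^{\rm mix}(X^\vee)\\
\downarrow{\scriptstyle v}&&\downarrow{\scriptstyle \iota}\\
D(X)&\xrightarrow{\ {\rm Kos}\ }&DK(X^\vee)
\end{array}\tag{$*$}$$

relating Koszul duality for mixed sheaves to an equivalence between constructible sheaves and $K$-motives. We prove the following version for all groups and coefficients.

**Theorem A.** *For every $G$ and $\Lambda$ there is a commutative diagram whose rows are equivalences:*

$$\begin{array}{ccc}
D^{\rm mix}(X)&\xrightarrow{\ \widehat{\rm Kos}\ }&D^{\rm mix}(X^\vee)\\
\uparrow{\scriptstyle \tau=0}&&\uparrow{\scriptstyle \beta=0}\\
D^{\tau}(X)&\xrightarrow{\ \widetilde{\rm Kos}\ }&Dk(X^\vee)\\
\downarrow{\scriptstyle \tau=1}&&\downarrow{\scriptstyle \beta=1}\\
D(X)&\xrightarrow{\ {\rm Kos}\ }&DK(X^\vee).
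\end{array}$$

*The middle row sends Bott–Samelson tilting objects to Bott–Samelson motives, the twist $(-1)$ to $(1)[2]$, and $\tau$ to $\beta$.*

The middle row is the new part. The category $D^\tau(X)$ consists of motivic sheaves and carries a Bott element $\tau:\mathbf 1\to\mathbf 1(1)$. For $\Lambda=\mathbb F_p$ it is the ordinary category of stratified Tate motives on $X/\mathbb C$. The category $Dk(X^\vee)$ is built from correspondences in connective $K$-theory, and $\beta$ is the Bott element of $K$-theory. The category $D^{\rm mix}$ is the homotopy category of even parity complexes, as in [AR2].

The square $(*)$ arises when this family of equivalences is constant. Call a $\Lambda$-linear triangulated functor $f$ *degrading* for an autoequivalence $\langle1\rangle$ if some isomorphism $f\circ\langle 1\rangle\cong f$ induces isomorphisms
$$\textstyle\bigoplus_m\operatorname{Hom}(M,N\langle m\rangle)\cong\operatorname{Hom}(fM,fN).$$
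A *Betti realisation* is a functor $v$ as in $(*)$ that is degrading for $(1)$. A *Beilinson realisation* is a functor $\iota$ that is degrading for $(1)[2]$. Both are required to preserve the Bott–Samelson object of each word. A prime is *bad* if it is bad for some finite type subdiagram of the Dynkin diagram.

**Theorem B.** *Let $G$ be of finite or affine type, possibly twisted. The following are equivalent.*

1. *Every bad prime is invertible in $\Lambda$.*
2. *There is a Betti realisation for $X$.*
3. *There is a Beilinson realisation for $X^\vee$.*
4. *Both exist, $(*)$ commutes, and $v$ restricts to the inclusion on parity complexes.*

*If $\mathbb Q\subset\Lambda$, then (4) holds for every Kac–Moody group.*

In particular, $(*)$ exists over $\mathbb Z$ in types $A_n$, $A_n^{(1)}$ and $A_2^{(2)}$.

The failure of $(*)$ can be visible on characters. Let $\Lambda$ be a field of characteristic $p$. Let $T_w$ be the indecomposable tilting perverse sheaves on $X$ and $\mathcal E_w$ the indecomposable parity sheaves on $X^\vee$. Let $h_{y,w}$ be the total dimension of the stalk of $\mathcal E_{w^{-1}}$ at $y^{-1}$, which is the value at $1$ of a $p$-Kazhdan–Lusztig polynomial.

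**Theorem C.** (1) *One has $(T_w:\Delta_y)\le h_{y,w}$. Equality holds if there is a Betti or a Beilinson realisation.*

(2) *For every prime $p$ and every $n\geq p$ there are a Kac–Moody group with $n+1$ simple roots and elements $y,w$ such that $(T_w:\Delta_y)\le p$ and $h_{y,w}=n+1$. For $p=2$ one can take $G=\mathrm{SO}_{2n+3}$.*

We now compare these results with earlier work. Graded Koszul duality is due to [BGS, BY] in characteristic zero and to [AMRW, RV] for modular coefficients. The bottom row of Theorem A is a specialisation of the universal Koszul duality of Eberhardt–Eteve [EE]. Their Struktursatz, which builds on Taylor [Ta], is our main input. They obtain the vertical arrows of $(*)$ when $\mathbb Q\subset\Lambda$.

The existence of $v$ for modular coefficients is a known problem, see [Wi, Remark 3.10]. Achar–Riche [AR2] construct $v$ for reductive groups in good characteristic and deduce a formality theorem. They expect formality in bad characteristic as well [AR2, §1.4]. Corollary 5.5 shows that it fails there. Riche [Ri] constructs a degrading functor for loop groups under bounds such as $p>n$ in type $B_n$ and $p>31$ in type $E_8$. He expects that good characteristic suffices. Theorem B proves this and shows that it is optimal.

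Section 2 introduces $D^\tau(X)$ and Section 3 introduces $Dk(X^\vee)$. In Section 4 we construct tilting objects and prove Theorem A. Section 5 proves Theorems B and C. The appendix lists the facts on weight structures that we use.

**Remark.** (1) For reductive groups, [Eb] uses projective objects in place of tilting objects. The two normalisations differ by Ringel duality [BBM].

(2) In indefinite type, Theorem C shows that every prime can obstruct $(*)$. We do not determine the obstructing primes for a given indefinite Cartan matrix. We also do not treat a monoidal version of Theorem A.

## 2. Motivic sheaves and the Bott element

### 2.1. Construction

The following construction is modelled on the description of cellular $\mathbb C$-motivic spectra as a one-parameter deformation [GIKR, Ps].

Let $\mathsf H_B$ be the commutative algebra representing Betti cohomology in the $\infty$-category of integral motives over $\mathbb C$. The localising subcategory generated by the $\mathbb Z(-m)$, $m\ge0$, is closed under tensor products. The right adjoint of its inclusion therefore gives a map of commutative algebras $\mathsf H\to\mathsf H_B$.

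For a complex variety $Y$, consider modules over the pullback of $\mathsf H\otimes\Lambda$ in $\mathrm{SH}(Y)$, with unit $\mathbf 1$. These categories have six functors [CD, §7.2]. Put $\{1\}=(1)[2]$. Then $f^!=f^*\{d\}$ for $f$ smooth of relative dimension $d$. Motivic cohomology vanishes in negative weights, so on any affine space
$$\textstyle\bigoplus_{m,i}\operatorname{Hom}(\mathbf 1,\mathbf 1(m)[i])=\Lambda[\tau],\qquad \tau:\mathbf 1\to\mathbf 1(1).\tag{2.1}$$
By Suslin's computation of the motivic cohomology of $\mathbb C$, the spectrum $\mathsf H\otimes\mathbb F_p$ is mod $p$ motivic cohomology. We will not need this fact.

Take complex points and extend scalars along $\mathsf H\to\mathsf H_B$. This gives a functor $\mathrm{re}$ to sheaves of $\Lambda$-modules which inverts $\tau$. It commutes with the six functors on objects of geometric origin, by [Ay] and [CD, Theorem 4.4.25].

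Let $Y$ be stratified by affine spaces $j_S:S\to Y$. Define $D^\tau(Y)$ as the thick subcategory generated by the objects $j_{S!}\mathbf 1(m)$. For ind-varieties, take the union over finite closed unions of strata. We call $j_S^*M$ and $j_S^!M$ the *stalks* and *costalks* of $M$. By (2.1), the category $D^\tau(S)$ is that of perfect complexes of graded $\Lambda[\tau]$-modules.

### 2.2. Flag varieties and translation functors

Let $W$ be the Weyl group and $j_w:X_w\to X$ the Bruhat cells. Put
$$\Delta_w=j_{w!}\mathbf 1[\ell(w)],\qquad \nabla_w=j_{w*}\mathbf 1[\ell(w)].$$
We use the same symbols for their images under $\mathrm{re}$. For a simple reflection $s$, let $\pi_s:X\to G/P_s$ be the projection and put $\theta_s=\pi_s^*\pi_{s*}$.

For a word $\underline w=(s_1,\dots,s_n)$, let $\rho:Z_{\underline w}\to X$ be the Bott–Samelson map. The fibre of $Z_{\underline ws}$ over $w$ is the preimage in $Z_{\underline w}$ of the line $\pi_s^{-1}\pi_s(w)$. By induction, the fibre of $Z_{\underline w}$ over $w$ has a torus-stable affine paving $\mathcal C(\underline w,w)$. In the Hecke algebra with $(H_s+1)(H_s-q)=0$ one has
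$$(1+H_{s_1})\cdots(1+H_{s_n})=\sum_{w}\ \sum_{C\in\mathcal C(\underline w,w)}q^{\dim C}H_w.\tag{2.2}$$
The variety $Z_{\underline x}\times_XZ_{\underline y}$ is then paved by cells $X_w\times C\times C'$.

Put $E_{\underline w}=\rho_*\mathbf 1$. Its stalks are sums of objects $\mathbf 1\{m\}$. Its Verdier dual is $\mathbb DE_{\underline w}\cong E_{\underline w}\{n\}$, so the same is true of its costalks. The objects $E_{\underline w}(m)$ generate $D^\tau(X)$. Hence this category is stable under $\mathbb D$ and contains the $\nabla_w$. Dévissage to the pairs $(\Delta_w,\nabla_{w'})$ gives
$$\operatorname{Hom}(\mathrm{re}\,M,\mathrm{re}\,N)=\operatorname{colim}_m\operatorname{Hom}(M,N(m)).$$

Let $q_1,q_2$ be the projections from the complement of the diagonal in $X\times_{G/P_s}X$. Put $\sigma_s=q_{2!}q_1^*[1]$ and $\sigma'_s=q_{2*}q_1^*[1]$. Localisation gives triangles
$$\mathrm{id}\to\sigma_s\to\theta_s[1]\to,\qquad \theta_s[1]\to\sigma_s'\to\mathrm{id}(-1)\to.\tag{2.3}$$
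Their connecting maps are shifts and twists of the counit $\pi_s^*\pi_{s*}\to\mathrm{id}$ and the unit $\mathrm{id}\to\pi_s^!\pi_{s!}$.

Let $\mathcal D^{\le0}$ and $\mathcal D^{\ge0}$ be the closures under extensions of the objects $\Delta_w(m)[i]$ with $i\geq0$ and $i\le0$, respectively.

**Lemma 2.1.** *The functor $\sigma_s$ preserves $\mathcal D^{\ge0}$, and $\sigma_s'$ preserves $\mathcal D^{\le0}$. Identify $K_0(D^\tau(X))$ with the Hecke algebra by $H_w=[j_{w!}\mathbf 1]$ and $q=(-1)$, the Tate twist. Then $\sigma_s$ acts as right multiplication by $-H_s$.*

*Proof.* Let $w<ws$ and $N=\theta_s\Delta_w[1]$. There is a triangle $\Delta_{ws}\to N\to\Delta_w[1]\to$, and $\theta_s\Delta_{ws}[1]=N(-1)[-1]$. Now apply (2.3).

- We have $\sigma_s\Delta_w=\Delta_{ws}$.
- The object $\sigma_s\Delta_{ws}$ is an extension of $\Delta_{ws}$, $\Delta_{ws}(-1)[-1]$ and $\Delta_w(-1)$.
- The object $\sigma'_s\Delta_w$ is an extension of $\Delta_{ws}$, $\Delta_w[1]$ and $\Delta_w(-1)$.
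- The unit $\Delta_{ws}\to\pi_s^!\pi_{s!}\Delta_{ws}$ is an isomorphism on $X_{ws}$, by homotopy invariance. Hence $\sigma_s'\Delta_{ws}=\Delta_w(-1)$.

All claims follow. ∎

Dually to the first item, $\sigma_s'\nabla_w=\nabla_{ws}$ for $w<ws$.

### 2.3. The weight complex functor

Let $\mathrm{Par}(X)\subset D(X)$ be the category of summands of finite sums of the objects $\mathrm{re}\,E_{\underline w}[2m]$. Put $D^{\rm mix}(X)=K^b(\mathrm{Par}(X))$. The shift $[2]$ of $\mathrm{Par}(X)$ induces an autoequivalence $\{1\}$, and we set $(1)=\{1\}[-2]$.

**Proposition 2.2.** *The $E_{\underline w}\{m\}$ generate the heart of a bounded weight structure on $D^\tau(X)$. The functor $\mathrm{re}$ identifies this heart with $\mathrm{Par}(X)$. The weight complex functor $\mathrm{wt}:D^\tau(X)\to D^{\rm mix}(X)$ fits into fibre sequences of mapping spectra*
$$\operatorname{Map}(M,N(-1))\xrightarrow{\tau}\operatorname{Map}(M,N)\to\operatorname{Map}(\mathrm{wt}\,M,\mathrm{wt}\,N).\tag{2.4}$$

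*Proof.* Let $M,N$ be of the form $E_{\underline w}\{m\}$. Filter by strata and use (2.1). All terms lie in even cohomological degree. So $\bigoplus_{m,i}\operatorname{Hom}(M,N(m)[i])$ is a free $\Lambda[\tau]$-module with a basis in bidegrees $i=2m$.

It follows that $\operatorname{Hom}(M,N[i])=0$ for $i>0$, and that $\mathrm{re}$ is bijective on $\operatorname{Hom}(M,N)$. It also follows that the cofibre of $\tau$ is the truncation $\pi_0\operatorname{Map}(M,N)$. Theorem A.1 gives the weight structure. It also extends (2.4) from the heart to all objects, one variable at a time. ∎

The functors labelled $\tau=0$ and $\tau=1$ in Theorem A are $\mathrm{wt}$ and $\mathrm{re}$.

## 3. Connective $K$-motives on flag varieties

Flag varieties depend only on the Cartan matrix. So we may assume that the root datum of $G^\vee$ is free and of simply connected type, as in [EE]. Let $R$ be the group ring of its character lattice. Let $Z^\vee_{\underline w}\to X^\vee$ be the Bott–Samelson variety of the *reversed* word. Its equivariant and ordinary $K$-groups are
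$$B_{\underline w}=R\otimes_{R^{s_1}}\cdots\otimes_{R^{s_n}}R,\qquad \bar B_{\underline w}=B_{\underline w}\otimes_R\mathbb Z.$$
The cohomology of $Z^\vee_{\underline w}$ is generated in degree two. Hence the codimension filtration of $\bar B_{\underline w}$ is given by the powers of the augmentation ideal $\mathfrak m$, and $\mathfrak m^j/\mathfrak m^{j+1}$ has rank $\binom nj$.

### 3.1. Correspondences

Let $\mathcal K$ be the category whose objects are words, with
$$\mathcal K(\underline x,\underline y)=G_0(Z^\vee_{\underline x}\times_{X^\vee}Z^\vee_{\underline y})$$
and composition given by convolution. This group has as a basis the structure sheaves of the closures of the cells. Let $F^j$ be the span of those of dimension at most $\ell(\underline y)-j$.

The Riemann–Roch map, twisted by a Todd class, sends each basis element to the class of the cell closure plus terms of lower dimension. It respects convolution [CG, Theorem 5.11.11]. Hence $F$ is multiplicative, it splits over $\mathbb Q$ compatibly with composition, and by [CG, Theorem 8.6.7]
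$$\operatorname{gr}^j\mathcal K(\underline x,\underline y)=\operatorname{Hom}_{D(X^\vee)}(E^\vee_{\underline x},E^\vee_{\underline y}[2j])$$
compatibly with composition. Here $E^\vee_{\underline w}$ is the direct image of the constant sheaf on $Z^\vee_{\underline w}$.

For a filtered category $\mathcal C$, let $\operatorname{Rees}\mathcal C$ have objects $c\{a\}$, $a\in\mathbb Z$, and morphisms
$$\operatorname{Hom}(c\{a\},c'\{b\})=F^{b-a}\mathcal C(c,c').$$
Define $\operatorname{gr}\mathcal C$ in the same way using $\operatorname{gr}^{b-a}$. The identity of $c$ gives a map $\beta:c\{1\}\to c$. We write $K^b$ for the bounded homotopy category of the additive, idempotent complete hull. The right column of Theorem A is
$$D^{\rm mix}(X^\vee)=K^b(\operatorname{gr}\mathcal K_\Lambda)\longleftarrow Dk(X^\vee):=K^b(\operatorname{Rees}\mathcal K_\Lambda)\longrightarrow DK(X^\vee):=K^b(\mathcal K_\Lambda).$$
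The groups $F^j$ are the connective $K$-groups [Ca] of the fibre products. In the setting of [Eb], the last category is the category of $K$-motives, described through its pure objects.

Suppose a smooth projective variety $Y\to X^\vee$ admits a birational morphism $f:Z^\vee_{\underline w}\to Y$ over $X^\vee$. Then $f_*f^*=\mathrm{id}$. So $Y$ defines a summand of $\underline w$, cut out by the idempotent $f^*f_*\in F^0$.

### 3.2. Hypercohomology and Soergel bimodules

**Lemma 3.1.** *For every $\Lambda$, the action map*
$$\mathcal K(\underline x,\underline y)\otimes\Lambda\to\operatorname{Hom}(\bar B_{\underline x},\bar B_{\underline y})\otimes\Lambda$$
*is injective, and so is its associated graded map. In particular, it is split injective over $\mathbb Z$. A morphism lies in $F^j$ if and only if it sends $\mathfrak m^i$ to $\mathfrak m^{i+j}$ for all $i$.*

*Proof.* It suffices to show that hypercohomology $\mathbb H$ is faithful on shifts of Bott–Samelson complexes. The right adjoint of $\theta_s$ is $\theta_s[2]$. The projective bundle formula gives $\mathbb H\theta_s\cong\mathbb H\oplus\mathbb H[-2]$. So if $\mathbb H$ kills $f:\theta_sM\to N$, it kills the adjoint map $M\to\theta_sN[2]$.

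By induction we may therefore assume that $\underline x$ is empty. The map in question is then $H^*(j_e^!E^\vee_{\underline y})\to\mathbb H(E^\vee_{\underline y})$. It is injective because all costalks are even. ∎

The next lemma is a geometric form of Abe's description of the Hecke category [Ab]. Take any Kac–Moody root datum with the Cartan matrix of $G^\vee$, with character lattice $L$ and torus $S$. Let $\Lambda\subset\mathbb Q$, and let $\hat R$ be the completion of $\Lambda[L]$ at its augmentation ideal $I$. Put $M_{\underline x}=K_0^S(Z^\vee_{\underline x})\otimes_{\mathbb Z[L]}\hat R$.

Real roots are nonzero in $L$, so the $S$-fixed points of $Z^\vee_{\underline x}$ are isolated. Restriction to them embeds $M_{\underline x}$ in a sum of copies of $\hat R$ and is an isomorphism over the fraction field. Group the fixed points by their images in $X^\vee$. Call a linear map *block diagonal* if it respects the resulting decompositions over the fraction field.

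**Lemma 3.2.** *The block diagonal maps form a direct summand of $\operatorname{Hom}_{\hat R}(M_{\underline x},M_{\underline y})$. Its reduction modulo $I$ is $\mathcal K_\Lambda(\underline x,\underline y)$.*

*Proof.* Let $Y=Z^\vee_{\underline x}\times_{X^\vee}Z^\vee_{\underline y}$. By the cellular fibration lemma [CG, §5.5],
$$G_0^S(Y)\otimes\hat R\to\operatorname{Hom}_{\hat R}(M_{\underline x},M_{\underline y})$$
is a map of finite free modules which reduces to the map of Lemma 3.1. It is therefore split injective. So its image is determined by its span over the fraction field. By the localisation theorem, this span is generated by the matrix units belonging to the fixed points of $Y$. These are the pairs of fixed points with the same image in $X^\vee$. ∎

For the free datum of $G^\vee$, the group $W$ acts faithfully on $R$. So the block diagonal maps are exactly the bimodule maps. Since completion is flat, we obtain
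$$\mathcal K(\underline x,\underline y)=\operatorname{Hom}_{R\otimes R}(B_{\underline x},B_{\underline y})\otimes_R\mathbb Z.\tag{3.1}$$

## 4. Tilting objects and Koszul duality

Call an object of $D^\tau(Y)$ *tilting* if its stalk and costalk on each stratum of dimension $d$ are finite sums of objects $\mathbf 1(m)[d]$. Let $M,N$ be tilting. Filtering by strata shows that $\operatorname{Hom}(M,N(m)[i])=0$ for $i\neq0$. It also shows that $\bigoplus_m\operatorname{Hom}(M,N(m))$ is a free $\Lambda[\tau]$-module, with subquotients $\bigoplus_m\operatorname{Hom}(j_S^*M,j_S^!N(m))$. Therefore
$$F^j=\operatorname{Hom}(M,N(-j))\subset\operatorname{Hom}(\mathrm{re}\,M,\mathrm{re}\,N)$$
is a finite filtration with free graded pieces, compatible with change of coefficients. A pair of summands $\mathbf 1(a)[d]$ of a stalk of $M$ and $\mathbf 1(b)[d]$ of the corresponding costalk of $N$ contributes one basis element to $\operatorname{gr}^{b-a}$.

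### 4.1. Bott–Samelson varieties

Let $\underline w=\underline w's$ have length $n$. The projection $g:Z_{\underline w}\to Z_{\underline w'}$ is a $\mathbb P^1$-bundle with a section $i$. Let $j$ be the inclusion of the complement of the section. Then $a=gj$ is an $\mathbb A^1$-bundle. Inductively, this stratifies $Z_{\underline w}$ by $2^n$ affine spaces with smooth closures.

We define *big* objects recursively. On a point, a big object is one isomorphic to $\mathbf 1$. An object $\mathcal P\in D^\tau(Z_{\underline w})$ is big if $g_*\mathcal P=0$ and $\mathcal P'=i^*\mathcal P$ is big. The same definition applies in $D(Z_{\underline w})$. So do the proofs of parts (1) and (2) below, ignoring twists.

**Lemma 4.1.** (1) *A big object satisfies $j^*\mathcal P\cong a^*\mathcal P'(1)[1]$ and $i^!\mathcal P\cong\mathcal P'(1)$. On a stratum of dimension $d$ it has stalk $\mathbf 1(d)[d]$ and costalk $\mathbf 1(n)[d]$. In particular, it is tilting.*

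(2) *Big objects exist and are unique up to isomorphism. Moreover, $\mathbb D\mathcal P\cong\mathcal P(-n)$.*

(3) *One has $\operatorname{End}(\mathrm{re}\,\mathcal P)=\Lambda\cdot\mathrm{id}\oplus F^1$.*

*Proof.* (1) The functor $a^*$ is fully faithful, and its image contains the generators. So $j^*\mathcal P=a^*N$ for some $N$. Apply $g_*$ to the two localisation triangles. Since $g_*\mathcal P=0$, we get $N\{-1\}\cong i^*\mathcal P[-1]$ and $i^!\mathcal P\cong N[-1]$. This gives the two formulas. The stalks and costalks follow by induction.

(2) Let $\mathcal P'$ be big on $Z_{\underline w'}$. Consider the composite
$$i_*\mathcal P'=i_*i^!g^!\mathcal P'\to g^!\mathcal P'\to i_*i^*g^!\mathcal P'=i_*\mathcal P'(1)[2].$$
It vanishes because $\mathcal P'$ is tilting. So the first arrow lifts to a map $h:i_*\mathcal P'\to j_!a^!\mathcal P'$. The composite of $g_!h$ with the isomorphism $a_!a^!\mathcal P'\to\mathcal P'$ is the identity, since $gi=\mathrm{id}$. Hence the fibre of $h$ is big.

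For uniqueness, take two big objects. They are tilting, so an isomorphism on the open stratum extends to a morphism between them. Its cone $C$ satisfies $g_*C=0$, and hence $j^*C\cong a^*i^*C(1)[1]$ as in (1). So $i^*C$ vanishes on the open stratum of $Z_{\underline w'}$. By induction $i^*C=0$, and then $C=0$.

Finally, (1) and induction show that $(\mathbb D\mathcal P)(n)$ is big.

(3) A stratum of dimension $d$ contributes one basis element in degree $n-d$. So $F^0$ is everything, and the ring $F^0/F^1$ has rank one. ∎

### 4.2. Tilting objects on flag varieties

Let $\mathcal P_{\underline w}$ be the big object on $Z_{\underline w}$. Put $\tilde T_{\underline w}=\rho_*\mathcal P_{\underline w}$ and $T_{\underline w}=\mathrm{re}\,\tilde T_{\underline w}$. For ordinary perverse sheaves, proper direct images of tilting objects are studied in [BBM].

**Proposition 4.2.** *The object $\tilde T_{\underline w}$ is tilting. Its stalk and costalk at $w$ are*
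$$\bigoplus_{C\in\mathcal C(\underline w,w)}\mathbf 1(\ell(w)+\dim C)[\ell(w)]\qquad\text{and}\qquad\bigoplus_{C\in\mathcal C(\underline w,w)}\mathbf 1(n-\dim C)[\ell(w)].$$

*Proof.* We have $Z_{\underline w}=Z_{\underline w'}\times_{G/P_s}X$. By Lemma 4.1(1) and base change, the localisation triangles of $\mathcal P_{\underline w}$ give triangles
$$\sigma_s\tilde T_{\underline w'}(1)\to\tilde T_{\underline w}\to\tilde T_{\underline w'}\to,\qquad \tilde T_{\underline w'}(1)\to\tilde T_{\underline w}\to\sigma_s'\tilde T_{\underline w'}(1)\to.\tag{4.1}$$
Lemma 2.1 and induction give $\tilde T_{\underline w}\in\mathcal D^{\ge0}\cap\mathcal D^{\le0}$. So $j_w^*\tilde T_{\underline w}[-\ell(w)]$ is a perfect complex of graded $\Lambda[\tau]$-modules with Tor-amplitude in degree zero. It is thus a graded projective module, and hence free.

A graded free module is determined by its class. By (4.1),
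$$[\tilde T_{\underline w}]=(1-q^{-1}H_{s_1})\cdots(1-q^{-1}H_{s_n}).$$
This is the image of (2.2) under the ring involution $q\mapsto q^{-1}$, $H_s\mapsto-q^{-1}H_s$. That gives the stalks. The costalks follow from $\mathbb D\tilde T_{\underline w}\cong\tilde T_{\underline w}(-n)$. ∎

Take $\Lambda=\mathbb Z$. Let $\mathcal A$ be the filtered category with $\mathcal A(\underline x,\underline y)=\operatorname{Hom}(T_{\underline x},T_{\underline y})$.

**Corollary 4.3.** (1) *The groups $\operatorname{gr}^j\mathcal A(\underline x,\underline y)$ and $\operatorname{gr}^j\mathcal K(\underline x,\underline y)$ are free of the same rank.*

(2) *The left column of Theorem A is equivalent to*
$$K^b(\operatorname{gr}\mathcal A_\Lambda)\longleftarrow K^b(\operatorname{Rees}\mathcal A_\Lambda)\longrightarrow K^b(\mathcal A_\Lambda).$$
*Here $\tilde T_{\underline w}(-a)$ corresponds to $\underline w\{a\}$, and $\tau$ to $\beta$.*

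*Proof.* (1) Both groups have bases indexed by the triples $(w,C,C')$ with $C\in\mathcal C(\underline x,w)$, $C'\in\mathcal C(\underline y,w)$ and
$$\ell(\underline y)-\ell(w)-\dim C-\dim C'=j.$$
For $\mathcal K$ we use that (2.2) depends only on $W$, and that reversing words replaces $w$ by $w^{-1}$.

(2) For a reduced word of $w$, the object $\tilde T_{\underline w}$ is supported on $\overline{X_w}$ and has rank one on $X_w$. Hence the $\tilde T_{\underline w}(m)$ generate $D^\tau(X)$, and their images generate $D(X)$ and $D^{\rm mix}(X)$.

In all three categories, these objects have no morphisms between them in nonzero cohomological degree. In degree zero, their morphisms are those of $\operatorname{Rees}\mathcal A_\Lambda$, $\mathcal A_\Lambda$ and $\operatorname{gr}\mathcal A_\Lambda$. For $D^{\rm mix}(X)$, both statements follow from (2.4) and the injectivity of $\tau$. Now apply Theorem A.1(2) and (4). ∎

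### 4.3. The Struktursatz

Let $U\subset B$ be the pro-unipotent radical. Let $\mathcal H$ be the monoidal category of constructible monodromic sheaves on $U\backslash G/U$ with integral coefficients [EE]. Its standard and costandard objects $\hat\Delta_w,\hat\nabla_w$ are the $!$- and $*$-extensions of the free local systems on the Bruhat cells. The unit is $\hat\Delta_e$. The rank one tilting object $\hat T_s$ is an extension of $\hat\Delta_e$ by $\hat\Delta_s$.

**Theorem 4.4** (Eberhardt–Eteve [EE]). *The convolutions $\hat T_{\underline w}=\hat T_{s_1}*\cdots*\hat T_{s_n}$ are tilting and generate $\mathcal H$. There is an exact monoidal functor $\mathbb V:\mathcal H\to D(R\otimes R)$, compatible with left and right monodromy, such that $\mathbb V(\hat T_s)=R\otimes_{R^s}R$. It is fully faithful on tilting objects.*

In particular, $\mathbb V(\hat T_{\underline w})=B_{\underline w}$. The map $\hat T_s\to\hat\Delta_e$ generates its Hom module, so $\mathbb V(\hat\Delta_s)$ is the kernel of the multiplication $R\otimes_{R^s}R\to R$. The object $\hat\nabla_s$ is inverse to $\hat\Delta_s$. By monoidality, every $\mathbb V(\hat\Delta_w)$ and $\mathbb V(\hat\nabla_w)$ is therefore free of rank one over $R$ and lies in degree zero.

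**Proposition 4.5.** *There is an isomorphism of unfiltered categories $\mathcal A\cong\mathcal K$, the identity on objects, with the following properties.*

1. *Multiplication by an element of $\mathfrak m\subset\bar B_{\underline w}$ lies in $F^1\mathcal A(\underline w,\underline w)$.*
2. *Let $\bar{\mathbb V}:D(X,\mathbb Q)=K^b(\mathcal A_{\mathbb Q})\to D(\mathbb Q)$ be induced by $\underline w\mapsto\bar B_{\underline w}\otimes\mathbb Q$. It sends every $\Delta_w$ and $\nabla_w$ to $\mathbb Q$.*

*Proof.* Let $r:G/U\to X$ be the projection. Locally on $X$, monodromic sheaves are sheaves of $R$-modules. Up to a shift, which we absorb in the notation, $r_!$ is the functor $-\otimes^L_R\mathbb Z$. It is computed by a finite Koszul complex. So $r_!$ sends $\hat\Delta_w,\hat\nabla_w$ to $\Delta_w,\nabla_w$. Dévissage along standard and costandard filtrations gives
$$\operatorname{Hom}(r_!\hat T_{\underline x},r_!\hat T_{\underline y})=\operatorname{Hom}(\hat T_{\underline x},\hat T_{\underline y})\otimes_R\mathbb Z=\mathcal K(\underline x,\underline y).$$
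The second equality uses Theorem 4.4 and (3.1).

Next we identify $r_!\hat T_{\underline w}$ with $T_{\underline w}$. Form the twisted product of the $\hat T_{s_i}$ on $P_{s_1}\times^U\cdots\times^UP_{s_n}/U$. Let $\mathcal Q$ be its $!$-direct image on $Z_{\underline w}$, with the corresponding shift. Then $r_!\hat T_{\underline w}=\rho_*\mathcal Q$, by the definition of convolution. The standard filtrations of the factors show that $\mathcal Q\in D(Z_{\underline w})$.

The sheaf $r_!\hat T_s$ on $\mathbb P^1$ is a tilting extension of $\Delta_e$ by $\Delta_s$. Its extension class is therefore a unit, so it has no cohomology. Pushing forward along the last factor first shows that $g_*\mathcal Q=0$. The restriction of $\hat T_s$ to $B/U$ is the unit, so $i^*\mathcal Q$ is the analogous object for $\underline w'$. Hence $\mathcal Q$ is big.

Fix isomorphisms $\mathcal Q\cong\mathrm{re}\,\mathcal P_{\underline w}$, using Lemma 4.1(2). They give $\mathcal A\cong\mathcal K$.

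(1) The ring $\bar B_{\underline w}$ is generated by the monodromy endomorphisms of the factors $\hat T_{s_i}$, and these act on $\mathcal Q$. The functor $\rho_*$ preserves $F$. So by Lemma 4.1(3), every $\mu\in\mathfrak m$ has the form $c+f$ with $c\in\mathbb Z$ and $f\in F^1$. Both $\mu$ and $f$ are nilpotent, so $c=0$.

(2) The functors $\bar{\mathbb V}r_!$ and $\mathbb V(-)\otimes^L_R\mathbb Q$ agree on tilting objects, and hence on $\mathcal H$ by Theorem A.1(2). Apply them to $\hat\Delta_w$ and $\hat\nabla_w$. ∎

### 4.4. Koszul duality

It remains to compare the two filtrations. For this we lift $\bar{\mathbb V}$ to motivic sheaves, using a variant of the vanishing cycle functor of [LNY].

Let $O=U^-B/B\subset X$ be the opposite big cell. Let $\chi:O\to\mathbb A^1$ be the sum of the coordinates on the negative simple root groups, and put $O_1=\chi^{-1}(1)$. We intersect both with a finite union of Schubert varieties containing the supports in question. Write $\Gamma$ for direct image to the point, and define
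$$\Phi(M)=\operatorname{fib}\big(\Gamma(O,M|_O)\to\Gamma(O_1,M|_{O_1})\big).$$
This functor commutes with $\mathrm{re}$, and $\Phi(\Delta_e)=\mathbf 1$.

The map $(\pi_s,\chi):O\to\pi_s(O)\times\mathbb A^1$ is an isomorphism. So $\Phi\circ\theta_s=0$ by homotopy invariance. By (2.3), we get $\Phi\sigma_s\cong\Phi$ and $\Phi\sigma_s'\cong\Phi(-1)$. Together with (4.1) and (2.1), this yields
$$\Phi(\Delta_w)=\mathbf 1,\qquad\Phi(\nabla_w)=\mathbf 1(-\ell(w)),\qquad\Phi(\tilde T_{\underline w})\cong\bigoplus_{j=0}^n\mathbf 1(j)^{\oplus\binom nj}.\tag{4.2}$$

**Theorem 4.6.** *The isomorphism $\mathcal A\cong\mathcal K$ identifies the filtrations.*

*Proof.* Both filtrations have free graded pieces, and the ranks agree by Corollary 4.3(1). So it suffices to prove $F^j\mathcal A_{\mathbb Q}\subset F^j\mathcal K_{\mathbb Q}$.

Work with rational coefficients on a finite union of Schubert varieties. Both $\Phi$ and $\bar{\mathbb V}$ send all standard and costandard sheaves to $\mathbb Q$. They are therefore exact for the perverse $t$-structure. Perverse sheaves form a finite length category with enough projectives [BGS, Theorem 3.3.1]. So both functors are represented on it by projective objects. These objects are isomorphic, because the two functors agree on the Grothendieck group. We obtain natural isomorphisms
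$$\Phi(T_{\underline w})\cong\bar B_{\underline w}\otimes\mathbb Q.$$

Filter this space by $N^i=\operatorname{Hom}(\mathbf 1,\Phi(\tilde T_{\underline w})(-i))$. By functoriality, elements of $F^j\mathcal A$ send $N^i$ to $N^{i+j}$. By (4.2), $N^0$ is the whole space and $\dim N^i/N^{i+1}=\binom ni$.

Proposition 4.5(1) now gives $\mathfrak m^i\otimes\mathbb Q\subset N^i$. The dimensions agree, so equality holds. Thus elements of $F^j\mathcal A_{\mathbb Q}$ raise the $\mathfrak m$-adic filtration by $j$. By Lemma 3.1, they lie in $F^j\mathcal K_{\mathbb Q}$. ∎

*Proof of Theorem A.* Theorem 4.6 gives an isomorphism of filtered categories $\mathcal A_\Lambda\cong\mathcal K_\Lambda$. Apply $K^b\operatorname{gr}$, $K^b\operatorname{Rees}$ and $K^b$. Then use Corollary 4.3(2) and Section 3.1. ∎

## 5. Realisation functors

### 5.1. Good primes

Say that $\mathcal K_\Lambda$ *splits* if its Hom modules have gradings which split $F$ and are compatible with composition. This holds for every $G$ when $\mathbb Q\subset\Lambda$, by Section 3.1.

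**Lemma 5.1.** *If $\mathcal K_\Lambda$ splits, then statement (4) of Theorem B holds.*

*Proof.* A splitting gives a section $\operatorname{gr}\mathcal K_\Lambda\to\operatorname{Rees}\mathcal K_\Lambda$. Its composite with the functor to $\mathcal K_\Lambda$ is degrading and induces $\iota$.

By Theorem A, the section also induces a section $\varsigma:D^{\rm mix}(X)\to D^\tau(X)$ of $\mathrm{wt}$. Put $v=\mathrm{re}\circ\varsigma$. Then $(*)$ commutes, and so $v$ is degrading.

For $E\in\mathrm{Par}(X)$, the weight complex of $\varsigma(E)$ is $E$. By Theorem A.1(3), $\varsigma(E)$ lies in the heart of the weight structure. On the heart, $\mathrm{wt}$ and $\mathrm{re}$ are the same equivalence with $\mathrm{Par}(X)$. Hence $v(E)\cong E$ naturally. ∎

**Proposition 5.2.** *Let $G$ be of finite or affine type, and let $\Lambda$ be obtained from $\mathbb Z$ by inverting the bad primes. Then $\mathcal K_\Lambda$ splits.*

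*Proof.* By Lemma 3.1, it suffices to grade each $\bar B_{\underline w}\otimes\Lambda$ so that two conditions hold. The grading must split the $\mathfrak m$-adic filtration, and each $\mathcal K_\Lambda(\underline x,\underline y)$ must be a graded submodule of the module of all linear maps.

*All types except $A_2^{(2)}$.* We use a substitute for the logarithm, an idea that appears in [AR1, Ri]. We need a root datum with lattice $L$ such that:

- every simple coroot maps $L\otimes\Lambda$ onto $\Lambda$;
- there is a $W$-equivariant linear map $\phi:L\otimes\Lambda\to I\subset\Lambda[L]$ with $\phi(\lambda)\equiv e^\lambda-1\pmod{I^2}$.

In affine type, send the null root to zero. The real roots then map onto a finite, possibly non-reduced, root system $\Psi$, and $W$ acts through its Weyl group. In finite type, let $\Psi$ be the root system. We treat the components of $\Psi$ separately.

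- In type $A_l$, take $L=\mathbb Z^{l+1}$ and $\phi(\epsilon_i)=e^{\epsilon_i}-1$.
- In types $B_l,C_l,BC_l$ with $l\geq2$ and $D_l$ with $l\ge4$, the prime $2$ is bad. Take $L=\mathbb Z^l$ and $\phi(\epsilon_i)=(e^{\epsilon_i}-e^{-\epsilon_i})/2$.
- In the exceptional types, take the root lattice and
$$\phi(\lambda)=\frac1{2h}\sum_{\alpha\in\Psi}\langle\lambda,\alpha^\vee\rangle(e^\alpha-1),$$
where $h$ is the Coxeter number. By Schur's lemma and a trace computation, $\sum_\alpha\langle\lambda,\alpha^\vee\rangle\alpha=2h\lambda$. The values $2h=12,24,24,36,60$ for $G_2,F_4,E_6,E_7,E_8$ are products of bad primes.

The map $\phi$ identifies $\hat R$ with a completed symmetric algebra, and $W$ preserves its grading. Each stage of the tower $Z^\vee_{\underline x}$ carries line bundles indexed by $L$. Substituting them into $\phi(\lambda)$ gives elements of $M_{\underline x}$. Their restrictions to the fixed points are $W$-translates of $\phi(\lambda)$, so these elements are homogeneous of degree one.

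The symbols of their images in $\bar B_{\underline x}\otimes\Lambda$ are the first Chern classes of the line bundles. These classes generate $H^*(Z^\vee_{\underline x},\Lambda)$, by the condition on the coroots. By Nakayama's lemma, our elements generate $M_{\underline x}$ as an $\hat R$-algebra.

So $M_{\underline x}$ is the completion of a graded ring. Its quotient $\bar B_{\underline x}\otimes\Lambda$ is graded and generated in degree one, which gives the first condition. Homogeneous components of block diagonal maps are block diagonal. The second condition thus follows from Lemma 3.2.

*Type $A_2^{(2)}$.* Here $\Lambda=\mathbb Z$. Use the lattice $L$ with basis the fundamental weights $\varpi_0,\varpi_1$, and with $\alpha_0=2\varpi_0-\varpi_1$ and $\alpha_1=-2\alpha_0$. Put $a=e^{\varpi_0}$ and $b=e^{\varpi_1}$. Then
$$\mathbb Z[L]^{s_0}=\mathbb Z[b^{\pm1},a+b/a],\qquad \mathbb Z[L]^{s_1}=\mathbb Z[a^{\pm1},b+a^4/b].$$
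The element $e^{\alpha_0}+e^{-\alpha_0}-2=(b-a^2)^2/(a^2b)$ is $W$-invariant. So it vanishes in every tensor factor of $\bar B_{\underline w}$.

Put $x=a-1$ and $\epsilon=b/a-a$. The quotient of $\mathbb Z[L]$ by this invariant is $\mathbb Z[x,\epsilon]/(\epsilon^2)$ with $1+x$ inverted. Up to localisation, the images of the two invariant subrings are generated by $2x+\epsilon$ and $x(x+\epsilon)$, and by $x$, respectively.

These generators are homogeneous for $\deg x=\deg\epsilon=1$. The iterated tensor product without localisation is a connected graded ring that is finite over $\mathbb Z$, so localising does not change it. Hence $\bar B_{\underline w}$ is graded and generated in degree one by the copies of $x$ and $\epsilon$.

The ring $H^*(X^\vee,\mathbb Q)$ is generated in degree two. Indeed, there are two Schubert classes in each positive degree. They are nonzero multiples of powers of the ample classes on the two partial flag varieties.

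For Kac–Moody flag varieties, the Erweiterungssatz [Gi, ARd] says that hypercohomology is fully faithful from parity complexes with rational coefficients to graded $H^*(X^\vee,\mathbb Q)$-modules. By Riemann–Roch, $\mathcal K_{\mathbb Q}(\underline x,\underline y)$ therefore consists of the maps commuting with the line bundles $a,b$ on $X^\vee$. Equivalently, it consists of the maps commuting with $x$ and $\epsilon$. This is a homogeneous condition. The same description holds over $\mathbb Z$, because the map of Lemma 3.1 is split injective. ∎

### 5.2. Bad primes

**Lemma 5.3.** *Let $W$ be finite. Suppose there is a degrading functor $v$ or $\iota$ whose image generates the target as a thick subcategory. Then there is an isomorphism of $\Lambda$-algebras*
$$K_0(X^\vee)\otimes\Lambda\cong H^*(X^\vee,\Lambda).$$

*Proof.* Choose a reduced word for each element of $W$. Let $A$ be the endomorphism algebra of their sum in $\mathcal K_\Lambda$. Both $D(X)$ and $DK(X^\vee)$ are equivalent to the category of perfect $A$-modules.

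By Theorem A, the degrading functor yields a tilting complex over $A$ with endomorphism algebra $\operatorname{gr}A$. Both algebras are free over $\Lambda$. By Rickard's theorem [Rk], their centres are isomorphic as $\Lambda$-algebras.

The variety $X^\vee$ defines a summand of the word for the longest element, with endomorphism ring $K_0(X^\vee)\otimes\Lambda$. The functor it represents is $\underline w\mapsto\bar B_{\underline w}\otimes\Lambda$, which is faithful by Lemma 3.1. So the centre of $A$ embeds in $K_0(X^\vee)\otimes\Lambda$. This embedding is onto, since $K_0(X^\vee)$ acts centrally on all correspondences. The same argument shows that the centre of $\operatorname{gr}A$ is $H^*(X^\vee,\Lambda)$. ∎

**Lemma 5.4.** *Let $G$ be simple and let $k$ be a field of bad characteristic $p$. Then the local $k$-algebras $K=K_0(X^\vee)\otimes k$ and $H=H^*(X^\vee,k)$ are not isomorphic.*

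*Proof.* Write $\mathfrak n$ for the maximal ideal and $l$ for the rank. Take $G^\vee$ simply connected. Then $K=R\otimes_{R^W}k$ by [St], so $\dim\mathfrak n/\mathfrak n^2\le l$ for $K$.

If $p$ is a torsion prime of $G^\vee$, then $H$ is not generated by its $l$-dimensional degree two part [De]. So $\dim\mathfrak n/\mathfrak n^2>l$ for $H$, and we are done.

The remaining cases are $(C_l,2)$ with $l\ge2$, and $(G_2,3)$. In both, the invariant quadratic form becomes a square modulo $p$. It is $\sum x_i^2=(\sum x_i)^2$ in the first case and $t_1^2+t_1t_2+t_2^2=(t_1-t_2)^2$ in the second. So $H$ contains an element $z\in\mathfrak n\setminus\mathfrak n^2$ with $z^2=0$. We show that $K$ contains no such element.

*Type $C_l$, $p=2$.* Put $x_i=e^{\epsilon_i}-1$. The relations of $K$ are the elementary symmetric functions in the $x_i^2/(1+x_i)$. Hence
$$K/\mathfrak n^4=k[x_1,\dots,x_l]\big/\big(\textstyle\sum x_i^2+\sum x_i^3,\ \mathfrak n^4\big).$$
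A square in characteristic two has no cubic terms. So $z^2=0$ forces $(\sum x_i)^2$ to divide $\sum x_i^3$. Setting $x_i=0$ for $i>2$ gives a contradiction, since $x_1^3+x_2^3$ is squarefree.

*Type $G_2$, $p=3$.* Write $R=\mathbb Z[a,b,c]/(abc-1)$. Put $f=a+b+c-3$ and $f'=a^{-1}+b^{-1}+c^{-1}-3$. The relations of $K$ are $f+f'$ and $ff'$, or equivalently $f+f'$ and $(f-f')^2$. The latter lies in $\mathfrak n^6$, because $f-f'=(a-1)(b-1)(c-1)$.

Square roots exist in the completed local ring. Write $a=st$, $b=s/t$ and $c=s^{-2}$. Use the coordinates $x=s^{1/2}-s^{-1/2}$ and $u=t^{1/2}-t^{-1/2}$. Then
$$f+f'=6x^2+(2+x^2)u^2+x^4.$$
After multiplying $u$ by a unit, we obtain in characteristic three
$$K/\mathfrak n^5=k[x,u]/(u^2-x^4,\mathfrak n^5).$$
This algebra has basis $1,x,\dots,x^4,u,ux,ux^2,ux^3$. Write $z=c_1x+c_2x^2+d\,u+\cdots$, where the dots denote the other basis elements, and suppose $z^2=0$. The coefficient of $x^2$ gives $c_1=0$, so $d\neq0$. The coefficient of $ux^2$ gives $c_2=0$. The coefficient of $x^4$ then gives $d^2=0$, a contradiction. ∎

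*Proof of Theorem B.* Proposition 5.2, extension of scalars and Lemma 5.1 show that (1) implies (4). Lemma 5.1 also gives the last assertion of the theorem. Clearly (4) implies (2) and (3).

Assume (2) or (3), and suppose that a bad prime $p$ is not invertible in $\Lambda$. Choose a map from $\Lambda$ to a field $k$ of characteristic $p$. Choose also a connected finite type subdiagram for which $p$ is bad. The categories of the corresponding Levi flag varieties are generated by the Bott–Samelson objects with letters in this subdiagram. So the realisation restricts to them. Lemma 5.3, tensored with $k$, now contradicts Lemma 5.4. ∎

**Corollary 5.5.** *Let $G$ be simple and let $k$ be a field of bad characteristic. Let $\mathbf E$ be the Ext-algebra of the sum of the indecomposable parity sheaves on $X$, with zero differential. Then $D(X)$ is not $k$-linearly equivalent, as a triangulated category, to the category of perfect dg-modules over $\mathbf E$. In particular, the dg-algebra of derived endomorphisms of this sum is not formal.*

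*Proof.* Shifting the summands, we may assume that they are even. Then $D^{\rm mix}(X)$ is the homotopy category of finitely generated, evenly graded, projective $\mathbf E$-modules. Totalisation is a degrading functor to perfect dg-modules whose image generates. An equivalence would therefore contradict Lemmas 5.3 and 5.4. ∎

### 5.3. Characters of tilting sheaves

In this section $\Lambda=k$ is a field of characteristic $p$. We normalise parity sheaves to be even.

*Proof of Theorem C(1).* On endomorphism rings, the functor $\operatorname{Rees}\mathcal K_k\to\operatorname{gr}\mathcal K_k$ is surjective with nilpotent kernel. So idempotents and isomorphisms lift. By Theorem A, the parity sheaf $\mathcal E_{w^{-1}}$ therefore lifts to an indecomposable tilting object $\tilde T_w\in D^\tau(X)$.

Compare the multiplicity of $\Delta_y$ in a tilting object with the dimension of the stalk at $y^{-1}$ of the corresponding parity complex. Both functions are additive. They agree on Bott–Samelson objects by Proposition 4.2, and these span the split Grothendieck group. Hence
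$$(\mathrm{re}\,\tilde T_w:\Delta_y)=h_{y,w}.\tag{5.1}$$
Since $T_w$ is a summand of $\mathrm{re}\,\tilde T_w$, the inequality follows.

Degrading functors preserve indecomposability, because a finite-dimensional graded algebra with local degree zero part is local. Suppose that $\iota$ exists. Then $\mathrm{Kos}^{-1}\iota(\mathcal E_{w^{-1}})$ is an indecomposable tilting sheaf. By the same additivity argument, its multiplicities are the $h_{y,w}$. So it is $T_w$, and equality holds.

Suppose that $v$ exists, and choose a reduced word $\underline y$ for $y$. The object $\mathrm{wt}\,\Delta_y$ agrees with $E_{\underline y}[\ell(y)]$ modulo the subcategory generated by the Bott–Samelson objects of smaller support. By (2.4), it is left orthogonal to that subcategory. The functor $v$ preserves both properties, so $v(\mathrm{wt}\,\Delta_y)\cong\Delta_y$. Dually, $v(\mathrm{wt}\,\nabla_y)\cong\nabla_y$. Thus $v(\mathrm{wt}\,\tilde T_w)$ is an indecomposable tilting sheaf with multiplicities $h_{y,w}$, and equality holds again. ∎

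For the second part we compare an intersection form, in the sense of [JMW], with its analogue in $K$-theory. Summands of direct images in generalised cohomology theories are also considered in [HW].

*Proof of Theorem C(2).* Let $G^\vee$ have simple roots $\alpha_0,\dots,\alpha_n$, where $\alpha_1,\dots,\alpha_n$ form a chain of type $A_n$. Join $\alpha_0$ only to $\alpha_1$, with
$$\langle\alpha_0,\alpha_1^\vee\rangle=-p,\qquad\langle\alpha_1,\alpha_0^\vee\rangle=-1.$$
For $p=2$ this is type $C_{n+1}$, so $G$ has type $B_{n+1}$.

Let $P\supset Q$ be the parabolic subgroups of $G^\vee$ belonging to $\{1,\dots,n\}$ and $\{2,\dots,n\}$. The Schubert line $\ell\subset G^\vee/P$ is stable under $Q$. Consider the map
$$P\times^Q\ell\to G^\vee/P.$$
It contracts a divisor $D\cong P/Q\cong\mathbb P^n$ to the base point. The normal bundle of $D$ is induced from the tangent weight $-\alpha_0$ of $\ell$, so it is $\mathcal O(-p)$. Away from $D$, the map is a bijection onto the union of the cells of the elements $s_i\cdots s_1s_0$, $0\le i\le n$.

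Let $f:Y\to X^\vee$ be its base change. Let $\Sigma=P/B^\vee\subset X^\vee$, and let $y$ be the longest element of $\langle s_1,\dots,s_n\rangle$. Define $w$ by $w^{-1}=s_n\cdots s_1s_0y$. Then $f^{-1}(\Sigma)=D\times\Sigma$. Both $Y$ and $\Sigma$ are smooth and receive birational morphisms from Bott–Samelson varieties. So they define objects as in Section 3.1.

*Cohomology.* Let $i$ be the inclusion of $\Sigma$ in $X^\vee$. The map $i^!f_*k\to i^*f_*k$ is induced by the Euler class of $\mathcal O(-p)$, which vanishes modulo $p$. So $f_*k$ has no summand supported on $\Sigma$. Away from $\Sigma$ it is the constant sheaf on an irreducible variety. Hence $f_*k=\mathcal E_{w^{-1}}$. Its stalk at $y$ is $H^*(\mathbb P^n,k)$, so $h_{y,w}=n+1$.

*$K$-theory.* Classes $\xi,\eta\in K_0(D)\otimes k$, pulled back to $D\times\Sigma$, define morphisms $\Sigma\to Y$ and $Y\to\Sigma$. By the self-intersection formula, their composite is
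$$\chi\big(D,\ \xi\eta\,(1-[\mathcal O(p)])\big)\cdot\mathrm{id}_\Sigma.$$
We have $K_0(D)\otimes k=k[x]/(x^{n+1})$ with $x=1-[\mathcal O(1)]$, and $1-[\mathcal O(p)]=x^p$. The pairing $\chi(D,\xi\eta)$ is perfect. So the displayed bilinear form has rank $n+1-p$. Therefore $Y$ contains $n+1-p$ copies of $\Sigma$ as a direct summand in $DK(X^\vee)$.

Under $\mathrm{Kos}$, the objects $Y$ and $\Sigma$ correspond to $\mathrm{re}\,\tilde T_w$ and $\mathrm{re}\,\tilde T_y$. By (5.1), these contain $\Delta_y$ with multiplicities $n+1$ and $1$. The sheaf $T_w$ is a summand of the complement of the $n+1-p$ copies of $\mathrm{re}\,\tilde T_y$. Hence
$$(T_w:\Delta_y)\le(n+1)-(n+1-p)=p.\qquad∎$$

## Appendix A. Weight structures

We use the following results of Bondarko [Bo, §§3.3, 4.3, 5.2] and Sosnilo [So, §3].

**Theorem A.1.** *Let $\mathcal C$ be an idempotent complete stable $\infty$-category. Let $\mathcal C_0$ be a full additive subcategory, closed under summands, which generates $\mathcal C$ as a thick subcategory. Assume that $\operatorname{Hom}(M,N[i])=0$ for $M,N\in\mathcal C_0$ and $i>0$.*

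1. *The category $\mathcal C_0$ is the heart of a bounded weight structure.*
2. *For any stable target, restriction is an equivalence from exact functors on $\mathcal C$ to additive functors on $\mathcal C_0$. In particular, the projection to the homotopy category $h\mathcal C_0$ extends to the weight complex functor $\mathcal C\to K^b(h\mathcal C_0)$.*
3. *An object lies in $\mathcal C_0$ if its weight complex is isomorphic to a complex concentrated in degree zero.*
4. *If the same Hom groups also vanish for $i<0$, then the weight complex functor is an equivalence.*
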